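\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[french,english]{babel}
\usepackage{hyperref}

\def\diam{\mathrm{Diam}}
\def\id{\mathrm{Id}}
\def\homeo{\mathrm{Homeo}}
\def\St{\mathrm{St}}
\def\ex{\mathrm{ex}}
\def\supp{\mathrm{Supp}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\hC}{\widehat{\mathbb{C}}}
\def\cB{\mathcal{B}} \def\cF{\mathcal{F}} \def\cK{\mathcal{K}}
\def\cL{\mathcal{L}} \def\cT{\mathcal{T}} \def\cU{\mathcal{U}}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}[section]
\newtheorem{theo2}[coro]{Theorem}
\newtheorem{prop}[coro]{Proposition}
\newtheorem{lemm}[coro]{Lemma}
\newtheorem{claim}[coro]{Claim}

\title{Canonical isotopies relative to closed sets on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

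\begin{document}
\maketitle
\sloppy

\begin{abstract}
Let $F$ be a closed set of fixed points of a surface homeomorphism $f$. B\'eguin, Crovisier and Le Roux proved that $f$ is isotopic to the identity relative to $F$ as soon as this holds relative to each finite subset of $F$. We show that, apart from the unavoidable exceptions, the isotopy can be chosen to depend continuously on both $f$ and $F$, and to preserve area when $f$ does. We deduce that the group of homeomorphisms isotopic to the identity relative to a proper closed set $F$ is homeomorphic to the Hilbert space. In particular, the orientation preserving homeomorphisms of the plane that fix a non-degenerate closed connected set pointwise form a contractible space, as these authors conjectured.
\end{abstract}

\selectlanguage{french}
\begin{abstract}
Soit $F$ un ferm\'e de points fixes d'un hom\'eomorphisme de surface $f$, dont toutes les parties finies sont non enlac\'ees. En dehors de quelques cas exceptionnels, nous construisons une isotopie de l'identit\'e \`a $f$, relative \`a $F$, qui d\'epend contin\^ument de $f$ et de $F$, et nous en donnons une version conservative. Ceci d\'emontre une conjecture de contractibilit\'e due \`a B\'eguin, Crovisier et Le Roux.
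\end{abstract}
\selectlanguage{english}

\tableofcontents

\section{Introduction}

\subsection{Main result}

In this paper $S$ is a connected, second countable, smooth surface with empty boundary. It may be non-compact or non-orientable. The group $\homeo(S)$ carries the compact-open topology. For a closed set $F\subset S$, we write $\homeo(S,F)$ for the pointwise stabilizer of $F$, and $\homeo_0(S,F)$ for the path component of the identity in this stabilizer. Following~\cite{BCL}, we call $F$ \emph{unlinked} for $f$ when $f\in\homeo_0(S,F)$. We call $F$ \emph{finitely unlinked} for $f\in\homeo(S,F)$ when it has a dense subset $F_0$ whose finite subsets are all unlinked.

The main theorem of B\'eguin, Crovisier and Le Roux~\cite[Theorem~1]{BCL} states that a finitely unlinked closed set is unlinked. Their isotopy results from infinitely many choices, made for one map $f$ and one set $F$. Our purpose is to construct all these isotopies at once.

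Let $S^+=S\cup\{\infty\}$ be the one-point compactification of $S$, the point $\infty$ being isolated if $S$ is compact. Closed subsets of $S$ are given the Fell topology: $F_n\to F$ means that $F_n\cup\{\infty\}$ tends to $F\cup\{\infty\}$ for the Hausdorff distance in $S^+$. We call $F$ \emph{exceptional} in the following cases:
\begin{itemize}
\item[--] $F$ is empty;
\item[--] $S$ is the plane or the projective plane, and $F$ is a single point;
\item[--] $S$ is the sphere, and $F$ has one or two points.
\end{itemize}
Let $\cU$ be the space of pairs $(f,F)$ such that $F$ is a non-exceptional closed set which is finitely unlinked for $f$.

\begin{theo}\label{t.main}
There exists a continuous map $\Phi\colon\cU\times[0,1]\to\homeo(S)$ such that, for every $(f,F)\in\cU$ and every $t\in[0,1]$,
\begin{enumerate}
\item $\Phi(f,F,0)=\id$ and $\Phi(f,F,1)=f$,
\item $\Phi(f,F,t)$ fixes $F$ pointwise,
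\item $\Phi(\id,F,t)=\id$.
\end{enumerate}
Moreover, $\cU$ is closed in the space of all pairs $(f,F)$ with $F$ non-exceptional.
\end{theo}

Exceptional sets are finite, so this contains the criterion of~\cite{BCL}, which is not used in the proof. For exceptional $F$, the homotopy type of $\homeo_0(S,F)$ is known from the work of Hamstrom and Yagasaki (\cite{hamstrom}, \cite[Theorem~1.1 and Lemma~2.1]{yagasaki}). When $F$ is exceptional and non-empty it is that of a circle, so no continuous choice of isotopies exists, even for fixed $F$. Thus Theorem~\ref{t.main} covers every non-empty closed set for which it can hold.

Continuity in $F$ yields estimates that do not depend on the complexity of~$F$.

\begin{coro}\label{c.uniform}
Let $S$ be a closed Riemannian surface and $\cF$ a compact family of non-exceptional closed sets, for instance all non-empty closed sets if $\chi(S)\leq0$.
\begin{enumerate}
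\item For a given $f$, the isotopies $\Phi(f,F,\cdot)$, where $F$ ranges over the elements of $\cF$ that are unlinked for $f$, have a common modulus of continuity on $S\times[0,1]$.
\item For every $\varepsilon>0$ there is $\delta>0$ with the following property. If $f$ is $\delta$-close to the identity and $F\in\cF$ is unlinked for $f$, then the isotopy $\Phi(f,F,\cdot)$ stays $\varepsilon$-close to the identity.
\end{enumerate}
\end{coro}

\begin{proof}
For the first item, the set $\cU\cap(\{f\}\times\cF)$ is compact. For the second, the continuous map $\Phi$ is equal to $\id$ on the compact set $\{\id\}\times\cF\times[0,1]$.
\end{proof}

\subsection{Spaces of homeomorphisms and unlinked continua}

For fixed $F$, the map $\Phi$ is a contraction of $\homeo_0(S,F)$. The construction also determines the topological type of this group.

\begin{theo}\label{t.hilbert}
For every non-exceptional closed set $F\neq S$, the group $\homeo_0(S,F)$ is homeomorphic to the Hilbert space $\ell^2$.
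\end{theo}

This was known when $F$ is a compact subpolyhedron, by the results of Hamstrom, Luke--Mason and Yagasaki~\cite{hamstrom,lukemason,yagasaki}. The contractibility in the following corollary was conjectured, for the plane, in~\cite[Section~1.2]{BCL}.

\begin{coro}\label{c.conjecture}
Let $S$ be the plane or the sphere, and $F$ a closed connected subset with more than one point. The group $\homeo^+(S,F)$ of orientation preserving elements of $\homeo(S,F)$ is contractible. If $F\neq S$, it is homeomorphic to $\ell^2$.
\end{coro}

\begin{proof}
This group is path connected by~\cite[Corollary~9.1]{BCL}, so it equals $\homeo_0(S,F)$. The set $F$ is infinite, hence non-exceptional, and Theorems~\ref{t.main} and~\ref{t.hilbert} apply.
\end{proof}

\subsection{Maximal unlinked sets and area}

Maximal unlinked sets are the input of Le Calvez's theory of transverse foliations~\cite{lecalvez}, which is often applied to conservative maps. It is natural to ask whether the isotopy may then be taken conservative too. Let $\mu$ be the area measure, finite or not, of a smooth Riemannian metric on $S$, and let $\homeo_\mu(S)$ be the group of homeomorphisms preserving $\mu$. Let $\cU_\mu$ be the set of pairs $(f,F)\in\cU$ with $f\in\homeo_\mu(S)$.

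\begin{theo}\label{t.area}
There exists a continuous map $\Phi_\mu\colon\cU_\mu\times[0,1]\to\homeo_\mu(S)$ satisfying items 1, 2 and 3 of Theorem~\ref{t.main}. For every non-exceptional closed set $F\neq S$, the group $\homeo_0(S,F)\cap\homeo_\mu(S)$ is homeomorphic to $\ell^2$.
\end{theo}

In particular, every non-exceptional maximal unlinked set of an area preserving homeomorphism is fixed by an area preserving isotopy from the identity to this homeomorphism. The boundary of $F$ is allowed to have positive area. For compact subpolyhedra whose boundary has zero area, see~\cite{yagasaki2}, which builds on work of Fathi~\cite{fathi} and Berlanga.

\subsection{Strategy for Theorem~\ref{t.main}}

Everything rests on the case of the Riemann sphere $\hC$. Let $\cK$ be the space of closed subsets of $\hC$ with at least three points. Given a homeomorphism $f$ and a set $E\in\cK$, not necessarily fixed by $f$, we \emph{straighten $f$ outside $E$} as follows. Each component $U$ of $\hC\setminus E$ is covered by the unit disk. We show that the lifts of $f\colon U\to f(U)$ extend to the unit circle, and we replace them by the barycentric extensions of their boundary values. On $E$ we keep $f$ unchanged. This selects one map in each isotopy class relative to $E$.

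\begin{theo}\label{t.straight}
There exists a continuous map $\St\colon\homeo(\hC)\times\cK\to\homeo(\hC)$ with the following properties.
\begin{enumerate}
\item $\St(f,E)$ coincides with $f$ on $E$, and is a diffeomorphism from $\hC\setminus E$ onto $\hC\setminus f(E)$.
\item $\St(\id,E)=\id$, and $\St(AfA^{-1},A(E))=A\,\St(f,E)A^{-1}$ for every conformal or anticonformal automorphism $A$ of $\hC$.
\item $f^{-1}\St(f,E)\in\homeo_0(\hC,E)$, and $\St(fh,E)=\St(f,E)$ for every $h\in\homeo_0(\hC,E)$.
\end{enumerate}
\end{theo}

Suppose that $F\in\cK$ is finitely unlinked for $f$. Then $\St(f,P)=\id$ for finite sets $P$ arbitrarily close to $F$, so $\St(f,F)=\id$ by continuity. Now let $E$ grow continuously from $F$ to the whole sphere. The map $\St(f,E)$ moves from the identity to $f$ and fixes $F$ throughout. This is the isotopy $\Phi$.

The barycentric extension is due to Douady and Earle~\cite{DE}, who used it to select representatives of Teichm\"uller classes. Earle and McMullen~\cite{EM} used it to construct isotopies of quasiconformal maps relative to the boundary. For quasiconformal $f$ and fixed $E$, straightening each complementary component is the idea behind the Douady--Earle section of the Teichm\"uller space of a closed set; see~\cite{DFM} and the references there. In that setting, bounds on the dilatation provide continuity at the points of $E$. The new point in Theorem~\ref{t.straight} is that continuity holds for arbitrary homeomorphisms, and jointly in $(f,E)$. Riemann maps and analytic coverings were also used by Oversteegen--Tymchatyn~\cite{OT} and Hoehn--Oversteegen--Tymchatyn~\cite{HOT}, to extend isotopies of planar continua and of uniformly perfect compacta. Like them, we rely on estimates for the lifts of small paths.

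\subsection{Organization of the paper}

In Section~\ref{s.boundary} we construct the boundary values of lifts and show that they vary continuously. Section~\ref{s.straight} proves Theorem~\ref{t.straight}. We then turn to arbitrary surfaces: Theorems~\ref{t.main}, \ref{t.hilbert} and~\ref{t.area} are proved in Sections~\ref{s.isotopy}, \ref{s.hilbert} and~\ref{s.area} respectively. The classical results that we use are stated in the appendix.

\part{The sphere}

\section{Boundary values of lifts}\label{s.boundary}

We denote by $\bbD$ the open unit disk and by $\bbS^1$ its boundary. Diameters in $\bbD$ are Euclidean, and distances in $\hC$ are spherical. A \emph{uniformization} of a domain $U\subset\hC$ is a holomorphic covering map $p\colon\bbD\to U$. A \emph{sector} is the convex cone in $\bbD$, with vertex $0$, over an arc of $\bbS^1$ of length less than $\pi$. A path \emph{crosses} a sector if it has a subpath that lies in the sector and joins its two radial sides.

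\subsection{Small paths}

The next two lemmas are variations on Koebe's classical lemma about arcs tending to the boundary; compare~\cite{LV}.

\begin{lemm}\label{l.harmonic}
Let $u_n$ be positive harmonic functions on $\bbD$ with $u_n(0)$ bounded, and let $\gamma_n\colon[0,1]\to\bbD$ be paths such that $\min_{\gamma_n}u_n\to+\infty$. Then $\diam(\gamma_n)\to0$.
\end{lemm}

\begin{proof}
By Harnack's inequality, $\min|\gamma_n|\to1$. If the conclusion fails, there is an integer $m\geq2$ such that infinitely many $\gamma_n$ cross a sector of angle $\pi/m$. For such an $n$, the reflections in the sides of this sector generate a group $D$ of order $2m$. The images of the crossing subpath under $D$ form a loop that winds once around $0$. On this loop, the harmonic function $\sum_{\sigma\in D}u_n\circ\sigma$ is at least $\min_{\gamma_n}u_n$. The minimum principle gives $2m\,u_n(0)\geq\min_{\gamma_n}u_n$, a contradiction.
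\end{proof}

\begin{lemm}\label{l.small}
Let $E_n\to E$ in $\cK$, and let $p_n\colon\bbD\to\hC\setminus E_n$ be holomorphic maps with $p_n(0)\to z$. Let $\gamma_n\colon[0,1]\to\bbD$ be paths such that $p_n\circ\gamma_n$ converges uniformly to a path $c$ that avoids $z$. Assume that one of the following holds:
\begin{itemize}
\item[(a)] $c$ is constant and its value belongs to $E$;
\item[(b)] $z$ belongs to $E$.
\end{itemize}
Then $\diam(\gamma_n)\to0$.
\end{lemm}

\begin{proof}
Choose a three-point set $T\subset E$ that contains the value of $c$ in case (a), and $z$ in case (b). After composing the $p_n$ with M\"obius maps that tend to the identity, we may assume that they take values in $Y=\hC\setminus T$. We equip $Y$ with its hyperbolic metric. Call an open set \emph{round} if it is an embedded hyperbolic ball of $Y$, or an embedded horocyclic neighborhood of a cusp together with its puncture. Every point of $\hC$ has a basis of round neighborhoods.

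We claim that there are an integer $N$ and numbers $R_n\to+\infty$ such that, for large $n$, the path $p_n\circ\gamma_n$ is a concatenation of $N$ paths, each contained in a round set at hyperbolic distance at least $R_n$ from $p_n(0)$. In case (a), take $N=1$ and round neighborhoods shrinking to the value of $c$; the points $p_n(0)$ stay away from this puncture. In case (b), cut $c$ into $N$ pieces, each contained in a round set whose closure avoids $z$; the points $p_n(0)$ tend to the puncture $z$.

Write $p_n=\lambda_n\circ k_n$, where $\lambda_n$ is a uniformization of $Y$ and $k_n\colon\bbD\to\bbD$ is holomorphic with $k_n(0)=0$. The components of the preimage of a round set under $\lambda_n$ are hyperbolic balls or horoballs, hence Euclidean disks. Those at hyperbolic distance at least $R_n$ from $0$ lie in an annulus $\{1-\varepsilon_n\leq|w|<1\}$ with $\varepsilon_n\to0$, so their diameter is at most $\varepsilon_n$. Hence the path $k_n\circ\gamma_n$ stays within $(N+1)\varepsilon_n$ of some point $\xi_n\in\bbS^1$. We conclude by applying Lemma~\ref{l.harmonic} to $u_n=\log(2/|k_n-\xi_n|)$.
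\end{proof}

We will also use this lemma for paths defined on non-compact intervals, by applying it to compact subpaths of at least half the diameter.

\subsection{Rays}

Fix $f\in\homeo(\hC)$, a set $E\in\cK$ and a component $U$ of $\hC\setminus E$. Let $p$ and $q$ be uniformizations of $U$ and $f(U)$. A \emph{lift} of $f$ is a homeomorphism $\tilde f$ of $\bbD$ such that $q\circ\tilde f=f\circ p$. A \emph{ray} for $p$ is a path $\beta\colon[0,1)\to\bbD$ such that $p(\beta(t))$ tends to a point of $E$ as $t\to1$. A lift sends the rays for $p$ bijectively to the rays for $q$.

\begin{lemm}\label{l.rays}~
\begin{enumerate}
\item Every ray converges to a point of $\bbS^1$, called its endpoint.
\item The endpoints of rays are dense in $\bbS^1$.
\item Two rays have the same endpoint if and only if their images under $\tilde f$ do.
\end{enumerate}
\end{lemm}

\begin{proof}
By Lemma~\ref{l.small}(a), the diameter of $\beta([t,1))$ tends to $0$ as $t\to1$. So $\beta$ converges, and its limit is not in $\bbD$ because $p$ omits $E$. This is item~1.

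For item~2, let $w_n\in\bbD$ tend to $\zeta\in\bbS^1$. A shortest segment from $p(w_n)$ to $E$ lifts to a ray $\beta_n$ starting at $w_n$. By the Schwarz lemma, the part of this segment at distance at least $\delta$ from $E$ has a hyperbolic length in $U$ that is bounded in terms of $\delta$ only. So if $\delta_n\to0$ slowly enough, the diameter of the lift of the part at distance at least $\delta_n$ from $E$ tends to $0$. After extraction, the remaining part of the segment converges to a point of $E$, and Lemma~\ref{l.small}(a) applies to its lift. Thus $\diam(\beta_n)\to0$, and the endpoints of the $\beta_n$ tend to $\zeta$.

Item~3 is a Lindel\"of type statement. Let $\beta_1,\beta_2$ be rays with a common endpoint, and let $a_j$ be the limit of $p\circ\beta_j$. Identify the domain of $p$ with the upper half-plane so that the endpoint is $\infty$. For large $R$, let $w_j(R)$ be the last point of $\beta_j$ on the half-circle $\{|w|=R\}$, and let $\sigma_j(R)$ be the arc of this half-circle from $w_j(R)$ to $iR$.

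We claim that $p(\sigma_j(R))$ converges to $a_j$ as $R\to\infty$. Otherwise there are $R_n\to\infty$ and $x_n\in\sigma_j(R_n)$ such that $p(x_n)\to z\neq a_j$. Let $A_n$ be a conformal map from $\bbD$ onto the half-plane with $A_n(0)=x_n$. Either $x_n=w_j(R_n)$, or the hyperbolic geodesics from $x_n$ to $w_j(R_n)$ and to $\infty$ make an angle at least $\pi/2$. In both cases, the image under $A_n^{-1}$ of the part of $\beta_j$ after $w_j(R_n)$ has diameter at least $1$. This contradicts Lemma~\ref{l.small}(a) for the maps $p\circ A_n$, and proves the claim.

Both arcs contain $iR$, so $a_1=a_2$. The path $\sigma(R)=\sigma_1(R)\cup\sigma_2(R)$ joins $w_1(R)$ to $w_2(R)$, and $q(\tilde f(\sigma(R)))$ converges to $f(a_1)$. By Lemma~\ref{l.small}(a), the diameter of $\tilde f(\sigma(R))$ tends to $0$. Hence $\tilde f\circ\beta_1$ and $\tilde f\circ\beta_2$ have the same endpoint. The converse follows by considering $f^{-1}$.
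\end{proof}

\subsection{Extension to the circle}

\begin{prop}\label{p.boundary}~
\begin{enumerate}
\item Every lift extends to a homeomorphism of $\overline\bbD$.
\item Let $(f_n,E_n)\to(f,E)$ in $\homeo(\hC)\times\cK$, let $z\notin E$, and let $U_n$ and $U$ be the components of $z$ in $\hC\setminus E_n$ and $\hC\setminus E$. After extraction, there are uniformizations $p_n,q_n,p,q$ of $U_n,f_n(U_n),U,f(U)$, with $p(0)=z$, and corresponding lifts $\tilde f_n,\tilde f$, such that $p_n\to p$ and $q_n\to q$ locally uniformly on $\bbD$, and $\tilde f_n\to\tilde f$ uniformly on $\overline\bbD$.
\end{enumerate}
\end{prop}

\begin{proof}
We work in the setting of item~2. Lemma~\ref{l.hejhal} provides uniformizations $p_n\to p$ and $q_n\to q$ with $p_n(0)=z$ and $q_n(0)=f_n(z)$. Let $\tilde f_n$ and $\tilde f$ be the lifts that fix $0$. Local inverse branches of $q$ are limits of local inverse branches of $q_n$. So every point of $\bbD$ has a disk neighborhood on which $\tilde f$ is a uniform limit of lifts of $f_n\circ p_n$ through $q_n$. If $\tilde f_n\to\tilde f$ at one point of such a disk, these lifts coincide with $\tilde f_n$ for large $n$. By connectedness, $\tilde f_n\to\tilde f$ locally uniformly on $\bbD$. The same holds for the inverses.

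\begin{claim}\label{c.equi}
Let $\gamma_n\colon[0,1]\to\bbD$ be paths. Then $\diam(\gamma_n)\to0$ if and only if $\diam(\tilde f_n(\gamma_n))\to0$.
\end{claim}

\begin{proof}
By symmetry, and after extraction, it is enough to rule out the case where $\diam(\tilde f_n(\gamma_n))\to0$ while $\diam(\gamma_n)$ is bounded away from $0$. In this case $\min|\gamma_n|\to1$, because $\tilde f_n$ and $\tilde f_n^{-1}$ converge locally uniformly. After another extraction, all the $\gamma_n$ cross the sector over a fixed arc $J$.

Let $\beta$ be a ray for $p$ whose endpoint $\zeta$ is interior to $J$. Let $a\in E$ be the limit of $p\circ\beta$, and $\xi$ the endpoint of $\tilde f\circ\beta$. Choose $t_n\to1$ so slowly that the points $x_n=\beta(t_n)$ satisfy
$$
p_n(x_n)\to a,\qquad \tilde f_n(x_n)\to\xi,\qquad |x_n|<\min|\gamma_n|\ \text{ for large } n.
$$
Let $\tau_n$ be the ray for $p_n$ that starts at $x_n$ and lifts a shortest segment from $p_n(x_n)$ to $E_n$. Then $p_n(\tau_n)$ converges to $a$, and $q_n(\tilde f_n(\tau_n))$ converges to $f(a)$. By Lemma~\ref{l.small}(a), the diameters of $\tau_n$ and $\tilde f_n(\tau_n)$ tend to $0$. So these sets converge to $\zeta$ and $\xi$ respectively.

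For large $n$, the ray $\tau_n$ lies inside the sector and joins $x_n$ to the unit circle, so it meets $\gamma_n$. Therefore $\tilde f_n(\gamma_n)$ meets $\tilde f_n(\tau_n)$, and converges to $\xi$. Thus $\xi$ does not depend on the choice of $\beta$. This contradicts items 2 and 3 of Lemma~\ref{l.rays}.
\end{proof}

Apply the claim to a constant sequence, choosing the $\gamma_n$, or their images, to be segments. We find that $\tilde f$ and $\tilde f^{-1}$ are uniformly continuous. This gives item~1, since any lift fixes $0$ after a change of the uniformization $q$.

For item~2, let $w_n\in\bbD$ tend to $\zeta\in\overline\bbD$. Choose $w'_n\in\bbD$ tending to $\zeta$ so slowly that $\tilde f_n(w'_n)\to\tilde f(\zeta)$. The claim, applied to the segments $[w_n,w'_n]$, gives $\tilde f_n(w_n)\to\tilde f(\zeta)$. So the convergence is uniform.
\end{proof}

\section{Straightening outside a closed set}\label{s.straight}

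This section is devoted to Theorem~\ref{t.straight}. We write $\ex(\phi)$ for the barycentric extension of a circle homeomorphism $\phi$; its properties are listed in Theorem~\ref{t.DE}.

\subsection{Definition}

Let $f\in\homeo(\hC)$ and $E\in\cK$. We define $g=\St(f,E)$. On $E$ we put $g=f$. For a component $U$ of $\hC\setminus E$, choose $p,q,\tilde f$ as above, and let $\phi$ be the circle homeomorphism induced by $\tilde f$ (Proposition~\ref{p.boundary}). Conjugation by $\tilde f$ is an isomorphism $A\mapsto A'$ between the deck groups of $p$ and $q$. We have $\phi A=A'\phi$, hence $\ex(\phi)A=A'\ex(\phi)$. So the formula
$$
g\circ p=q\circ\ex(\phi)
$$
defines a diffeomorphism $g\colon U\to f(U)$. By naturality of $\ex$, it does not depend on the choice of $p,q,\tilde f$, even if antiholomorphic coverings are allowed.

We get a bijection $g$ of $\hC$ that satisfies items 1 and 2 of Theorem~\ref{t.straight}. At this stage we do not know that $g$ is continuous at the points of $E$.

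\subsection{Continuity}

\begin{prop}\label{p.continuity}
Let $(f_n,E_n)\to(f,E)$ in $\homeo(\hC)\times\cK$, and put $g_n=\St(f_n,E_n)$ and $g=\St(f,E)$. If $z_n\to z$, then $g_n(z_n)\to g(z)$.
\end{prop}

For a constant sequence $(f_n,E_n)$, the proposition says that $g$ is continuous, hence a homeomorphism. The general case then says that $\St$ is continuous.

\begin{proof}
It suffices to get the conclusion along some subsequence of any given subsequence, so we extract freely.

\medskip
\noindent\textit{First case: $z\notin E$.}
We use the notation of Proposition~\ref{p.boundary}. The boundary values $\phi_n$ of $\tilde f_n$ converge uniformly to the boundary values $\phi$ of $\tilde f$. So the homeomorphisms $e_n=\ex(\phi_n)$ converge uniformly to $e=\ex(\phi)$, and their inverses converge to $e^{-1}$. Write $z_n=p_n(w_n)$ with $w_n\to0$. Then $g_n(z_n)=q_n(e_n(w_n))$ tends to $q(e(0))=g(z)$.

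Similarly, a sequence $v_n\to g(z)$ can be written $v_n=q_n(w'_n)$ with $w'_n\to e(0)$, and $g_n^{-1}(v_n)=p_n(e_n^{-1}(w'_n))$ tends to $z$. We record this for the second case:
\begin{equation}\label{e.inverse}
\text{if } y\notin E \text{ and } v_n\to g(y), \text{ then } g_n^{-1}(v_n)\to y.
\end{equation}

\medskip
\noindent\textit{Second case: $z\in E$.}
Suppose for a contradiction that $g_n(z_n)\to g(y)$ with $y\neq z$. By~\eqref{e.inverse} we have $y\in E$, so $g(y)=f(y)$. Since $g_n=f_n$ on $E_n$, we have $z_n\notin E_n$ for large $n$.

Choose a uniformization $p_n$ of the component of $z_n$ with $p_n(0)=z_n$. Then choose $q_n$ and a lift $\tilde f_n$ whose boundary values $\phi_n$ satisfy $\ex(\phi_n)(0)=0$. Thus $q_n(0)=g_n(z_n)$ tends to $f(y)$, and
\begin{equation}\label{e.barycenter}
\int_{\bbS^1}\phi_n(\zeta)\,|d\zeta|=0.
\end{equation}
Put $w_n=\tilde f_n^{-1}(0)$. Then $p_n(w_n)=f_n^{-1}(q_n(0))$ tends to $y$. We will find a line separating $0$ from $w_n$ which is small and has a small image.

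Pick a third point $a\in E$, and a round circle $C$ through $a$ that separates $z$ from $y$. Let $C_n\to C$ be round circles such that $C_n$ meets $E_n$. The set $p_n^{-1}(C_n)$ is a closed one-dimensional submanifold of $\bbD$. Each of its components is a properly embedded line, which $p_n$ maps homeomorphically onto an open arc of $C_n$. For large $n$, the circle $C_n$ separates $p_n(0)$ from $p_n(w_n)$. So a transverse path from $0$ to $w_n$ meets $p_n^{-1}(C_n)$ an odd number of times, and meets some component $L_n$ an odd number of times. This line $L_n$ separates $0$ from $w_n$.

After parametrization at constant speed and extraction, the arcs $p_n(L_n)$ converge uniformly to a path in $C$, which avoids $z\in E$. Their images under $f_n$ converge uniformly to a path in $f(C)$, which avoids $f(y)\in f(E)$. Lemma~\ref{l.small}(b), applied to $p_n$ and then to $q_n$, gives
$$
\diam(L_n)\to0,\qquad \diam(\tilde f_n(L_n))\to0.
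$$
So $L_n\subset\Delta_n$ and $\tilde f_n(L_n)\subset\Delta'_n$, where $\Delta_n,\Delta'_n$ are closed Euclidean disks centered on $\bbS^1$ whose radii tend to $0$.

The set $\bbD\setminus\Delta_n$ is connected and contains $0$, so $L_n$ separates it from $w_n$. Hence $\tilde f_n(L_n)$ separates $\tilde f_n(\bbD\setminus\Delta_n)$ from $0$, and therefore $\tilde f_n(\bbD\setminus\Delta_n)\subset\Delta'_n$. By continuity, $\phi_n(\bbS^1\setminus\Delta_n)\subset\Delta'_n$. The modulus of the integral in~\eqref{e.barycenter} then tends to $2\pi$, a contradiction.
\end{proof}

\subsection{Invariance under isotopy}

It remains to prove item~3 of Theorem~\ref{t.straight}. As $r$ increases from $0$ to the diameter of the sphere, the closed $r$-neighborhood $E(r)$ of $E$ moves continuously from $E$ to $\hC$. So $r\mapsto f^{-1}\St(f,E(r))$ is a path in $\homeo(\hC,E)$ from $f^{-1}\St(f,E)$ to the identity.

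Now let $h\in\homeo_0(\hC,E)$. Assume first that $E$ is finite. By lifting an isotopy, we get a lift $\tilde h$ of $h$ that commutes with the deck group of $\hC\setminus E$. Its extension to the circle fixes the attracting fixed point of each hyperbolic deck transformation. These points are dense, since $\hC\setminus E$ has finite hyperbolic area. So $\tilde f\tilde h$ and $\tilde f$ have the same boundary values, and $\St(fh,E)=\St(f,E)$. A general $E$ is a limit of finite subsets of $E$, and the equality follows by continuity. Theorem~\ref{t.straight} is proved. \qed

\part{Surfaces}

\section{Construction of the isotopies}\label{s.isotopy}

We prove Theorem~\ref{t.main} by applying Theorem~\ref{t.straight} in the universal cover of $S$.

\subsection{Lifting to the sphere}

We fix a complete smooth Riemannian metric on $S$ for which every bounded harmonic function is constant. If $S$ is compact, any metric will do. Otherwise, take an exhaustion by compact subsurfaces $K_n$ and insert very long flat cylinders along the curves of $\partial K_n$. The metric is then complete, and there are compactly supported functions $\chi_n$, equal to $1$ on $K_n$, with $\int|\nabla\chi_n|^2\to0$. A harmonic function $u$ satisfies $\int\chi_n^2|\nabla u|^2\leq4\int u^2|\nabla\chi_n|^2$, so it is constant if it is bounded.

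By the uniformization theorem, the universal cover $\pi\colon X\to S$ is conformally equivalent to $\hC$, $\bbC$ or $\bbD$. The deck group $\Gamma$ acts by conformal or anticonformal automorphisms of $\hC$. If $X=\bbD$, the limit set of $\Gamma$ is the whole circle. Indeed, otherwise the harmonic measure of the orbit of a short arc outside the limit set would induce a non-constant bounded harmonic function on~$S$.

For a closed set $E\subset S$ we put
$$
\hat E=\pi^{-1}(E)\cup(\hC\setminus X).
$$
This set belongs to $\cK$ whenever $E$ is non-exceptional, and it depends continuously on $E$.

\begin{lemm}\label{l.extension}
A homeomorphism of $X$ that commutes with $\Gamma$ extends, by the identity outside $X$, to a homeomorphism of $\hC$. For such maps, convergence in $\homeo(X)$ implies uniform convergence of the extensions.
\end{lemm}

\begin{proof}
Let $g_n\to g$ be such homeomorphisms, and let $z_n\in X$ tend to $\zeta\in\partial X$. It is enough to prove that $g_n(z_n)\to\zeta$. Since $g_n^{-1}\to g^{-1}$, the sequence $g_n(z_n)$ leaves every compact subset of $X$. This settles the case $X=\bbC$.

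Let $X=\bbD$, and suppose after extraction that $g_n(z_n)\to\xi\in\bbS^1\setminus\{\zeta\}$. As the limit set is the whole circle, the pairs of endpoints of axes of hyperbolic elements of $\Gamma$ are dense in $\bbS^1\times\bbS^1$. Choose such an axis $A$ that separates $\zeta$ from $\xi$, and let $H$ be the half-plane bounded by $A$ on the side of $\zeta$. The set $A\cup\Gamma(0)$ lies in the $\Gamma$-orbit of a compact set. So the maps $g_n$ move its points by a hyperbolic distance at most $R$, for some $R$ independent of $n$.

Let $N$ be the set of points at hyperbolic distance more than $R$ from $H$. It is connected and disjoint from $g_n(A)$. It contains $g_n(x)$ for a point $x\in\Gamma(0)\setminus H$ close to $\xi$. Hence $N$ is disjoint from $g_n(H)$. But $g_n(z_n)$ belongs to both sets for large $n$, a contradiction.
\end{proof}

Let $\cL$ be the space of pairs $(f,F)$ such that $F$ is a non-exceptional closed set and $f\in\homeo(S)$ has a lift $\tilde f$ to $X$ that fixes $\pi^{-1}(F)$ pointwise. This lift is unique, so it is equal to its conjugates by $\Gamma$. We denote by $\hat f$ its extension to $\hC$ given by Lemma~\ref{l.extension}.

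\begin{lemm}\label{l.closed}
The set $\cL$ is closed among the pairs $(f,F)$ with $F$ non-exceptional, and $(f,F)\mapsto\hat f$ is continuous on $\cL$. If $F$ is non-exceptional and $f\in\homeo_0(S,F)$, then $(f,F)\in\cL$ and $\hat f\in\homeo_0(\hC,\hat F)$.
\end{lemm}

\begin{proof}
Let $(f_n,F_n)\in\cL$ tend to $(f,F)$, with $F$ non-exceptional. Then $f$ fixes $F$ pointwise. Choose points $x_n\in\pi^{-1}(F_n)$ tending to some $x\in\pi^{-1}(F)$, and let $\tilde f$ be the lift of $f$ that fixes $x$. Since $\tilde f_n(x_n)=x_n$, the lifts $\tilde f_n$ converge locally uniformly to $\tilde f$. So $\tilde f$ fixes $\pi^{-1}(F)$ pointwise, and $\hat f_n\to\hat f$ by Lemma~\ref{l.extension}. For the last assertion, lift an isotopy relative to $F$, starting from the identity of $X$. The lifted isotopy fixes $\pi^{-1}(F)$, and it extends to $\hC$ by the continuity just proved.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t.main}}\label{ss.end}

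Let $(f,F)\in\cL$, and let $E$ be a closed set containing $F$. By Theorem~\ref{t.straight}, the map $\St(\hat f,\hat E)$ is the identity outside $X$ and commutes with $\Gamma$. So it induces a homeomorphism of $S$, which we denote by $f_E$. Theorem~\ref{t.straight} and Lemma~\ref{l.closed} give the following properties.
\begin{itemize}
\item[(P1)] $f_E$ depends continuously on $(f,F,E)$.
\item[(P2)] $f_E=f$ on $E$, and $f_E$ is a diffeomorphism from $S\setminus E$ onto $S\setminus f(E)$.
\item[(P3)] $\id_E=\id$, and $(fh)_E=f_E$ for every $h\in\homeo_0(S,E)$.
\end{itemize}
For a non-empty closed set $E$ and $t\in[0,1)$, let $E^t$ be the closed neighborhood of $E$ of radius $t/(1-t)$, and let $E^1=S$. The map $(E,t)\mapsto E^t$ is continuous. Indeed, convergence of non-empty closed sets amounts to locally uniform convergence of their distance functions, and $d(\cdot,E^t)=\max(0,d(\cdot,E)-t/(1-t))$.

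We define a continuous map on $\cL\times[0,1]$ by
$$
\Phi(f,F,t)=f_{F^t}.
$$
It is an isotopy relative to $F$ from $f_F$ to $f$, and it is constant when $f=\id$. All the assertions of Theorem~\ref{t.main} will therefore follow from the equality
$$
\cU=\{(f,F)\in\cL \mid f_F=\id\}.
$$
If $(f,F)\in\cL$ and $f_F=\id$, the isotopy above shows that $F$ is unlinked, so $(f,F)\in\cU$. Conversely, let $(f,F)\in\cU$. Choose an increasing sequence of finite unlinked sets $P_n\subset F$ whose union is dense in $F$. Then $P_n\to F$, and $P_n$ is non-exceptional for large $n$. By Lemma~\ref{l.closed} and (P3), we have $(f,P_n)\in\cL$ and $f_{P_n}=\id$. By Lemma~\ref{l.closed} and (P1), we get $(f,F)\in\cL$ and $f_F=\id$. \qed

\section{Approximation by finite-dimensional manifolds}\label{s.hilbert}

In this section we fix a non-exceptional closed set $F\neq S$ and put $G=\homeo_0(S,F)$. By Theorem~\ref{t.main}, this is a closed subgroup of $\homeo(S)$. With the next section in view, we treat a subgroup of $G$ at the same time. Following~\cite{fathi}, we call a homeomorphism $g$ \emph{biregular} if $g_*\mu$ and $\mu$ have the same null sets. Let $G^*$ be the group of biregular elements of $G$. By (P2), if $g\in G^*$ then $g_E$ is biregular for every closed set $E\supset F$.

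\begin{prop}\label{p.AR}
The spaces $G$ and $G^*$ are absolute retracts.
\end{prop}

The idea is that straightening outside the union of $F$ and a finite set leaves only finitely many degrees of freedom.

\begin{lemm}\label{l.manifold}
Let $P$ be a finite subset of $S\setminus F$, and $E=F\cup P$. Then $M=\{g_E\mid g\in G\}$ is contained in $G^*$, and is a topological manifold of dimension $2\,\#P$.
\end{lemm}

\begin{proof}
The path $t\mapsto g_{E^t}$ shows that $g^{-1}g_E\in\homeo_0(S,E)$. So $M\subset G$, and by (P3) the map $g\mapsto g_E$ is a retraction from $G$ onto $M$. The elements of $M$ fix $F$ and are diffeomorphisms outside $F\cup P$, so they are biregular.

Choose open disks $D_p\ni p$, for $p\in P$, whose closures are pairwise disjoint closed disks in $S\setminus F$. Let $D=\prod_p D_p$, and regard $P$ as a point of $D$. By coning in each disk, we get a continuous family $(\sigma_x)_{x\in D}$ in $G$ with $\sigma_x(P)=x$ and $\sigma_P=\id$.

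Suppose that $h\in G$ fixes $P$ pointwise and is close enough to the identity. By Theorem~\ref{t.main}, the isotopy $h_t=\Phi(h,F,t)$ satisfies $h_t(P)\in D$ for every $t$. The isotopy $\sigma_{h_t(P)}^{-1}h_t$ then shows that $h\in\homeo_0(S,E)$.

Now fix $k\in M$. Define $\psi\colon D\to M$ by $\psi(x)=(k\sigma_x)_E$, and put $\theta(g)=k^{-1}g(P)$ for $g\in M$. Both maps are continuous, and $\theta\circ\psi$ is the identity of $D$ by (P2). Let $g$ belong to a small open neighborhood $W$ of $k$ in $M$. Then $\theta(g)\in D$, and the previous paragraph applies to $h=\sigma_{\theta(g)}^{-1}k^{-1}g$. By (P3),
$$
g=g_E=(k\sigma_{\theta(g)}h)_E=\psi(\theta(g)).
$$
So $\theta$ is a homeomorphism from $W$ onto the open subset $\psi^{-1}(W)$ of $D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.AR}]
Let $Z$ be $G$ or $G^*$. Choose an increasing sequence of finite sets $P_n\subset S\setminus F$ whose union is dense in $S\setminus F$, and put $E_n=F\cup P_n$. The formula $H_n(g,t)=g_{E_n^t}$ defines a homotopy in $Z$ between the identity map of $Z$ and the map $g\mapsto g_{E_n}$. By Lemma~\ref{l.manifold}, the latter factors through a manifold, hence through an absolute neighborhood retract.

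If $g_n\to g$ in $Z$ and $t_n\in[0,1]$, then $E_n^{t_n}\to S$, so $H_n(g_n,t_n)\to g_S=g$ by (P1). By Hanner's criterion (Theorem~\ref{t.hanner}), $Z$ is an absolute neighborhood retract. It is contracted by $\Phi$, so it is an absolute retract.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.hilbert}]
The group $G$ is closed in $\homeo(S)$, so it is separable and completely metrizable. Every neighborhood of the identity in $G$ contains all the homeomorphisms supported in some small disk of $S\setminus F$. Among them are area preserving twist maps making more and more turns, which have no convergent subsequence. So $G$ is not locally compact. We conclude by Proposition~\ref{p.AR} and Theorem~\ref{t.DT}.
\end{proof}

\section{Area preserving isotopies}\label{s.area}

To prove Theorem~\ref{t.area}, we correct the isotopies $\Phi$ by homeomorphisms that restore the area. Fathi's Theorem~\ref{t.fathi} provides such corrections on compact subsurfaces. The difficulty is to keep them small near $F$.

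\subsection{Realizing averages of measures}

A Radon measure on $S$ is called \emph{admissible} if it has the same null sets as $\mu$. Measures on $S$ are given the topology of convergence against compactly supported continuous functions. Let $K\subset S$ be a compact smooth subsurface. Let $m,m'$ be admissible measures that agree outside $K$ and give the same mass to each component of $K$. On each component, apply the map $\sigma$ of Theorem~\ref{t.fathi} to the normalized restrictions of $m$ and $m'$, and form $\sigma(m')\sigma(m)^{-1}$. We get a homeomorphism $h_K(m,m')$, supported in $K$, that sends $m$ to $m'$. It depends continuously on $(m,m')$, and it is the identity when $m=m'$.

\begin{prop}\label{p.average}
Let $\Lambda$ be a separable metrizable space. Suppose given, for each $s\in\Lambda$,
\begin{itemize}
\item[--] a closed set $F_s\subset S$, depending continuously on $s$;
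\item[--] a compact connected set $\cT_s\subset\homeo(S,F_s)$ containing $\id$, depending upper semi-continuously on $s$;
\item[--] a probability measure $\kappa_s$ carried by finitely many biregular elements of $\cT_s$, depending weakly continuously on $s$.
\end{itemize}
Put $\nu_s=\int g_*\mu\,d\kappa_s(g)$. Then there is a continuous family $h_s\in\homeo(S,F_s)$ such that $(h_s)_*\mu=\nu_s$, and $h_s=\id$ whenever $\kappa_s$ is the Dirac mass $\delta_{\id}$.
\end{prop}

\begin{proof}
Fix a metric $d\leq1$ on $S^+$. The topology of $\homeo(S)$ is that of uniform convergence on $S^+$ (see~\cite{arens}). Put $F_s^+=F_s\cup\{\infty\}$ and $a_s(x)=d(x,F_s^+)$. The \emph{trajectory} of $x$, for the parameter $s$, is the compact connected set $\{g(x)\mid g\in\cT_s\}$. It contains $x$.

\medskip
\noindent\textit{Step 1: cutting $\nu_s-\mu$ into small pieces.}
Choose finite open covers $\cB_k$ of $S^+$, for $k\geq1$, whose mesh tends to $0$, with $\cB_1=\cB_2=\{S^+\}$. We require each $\cB_k$ to be colored with four colors, so that distinct sets of the same color are disjoint. (Use a small neighborhood of $\infty$, and finitely many open stars of barycenters of vertices, edges and faces in the barycentric subdivision of a fine triangulation.) Let $(\psi_{k,B})_{B\in\cB_k}$ be a subordinate partition of unity. Choose $\eta_k>0$ such that each $B\in\cB_k$ contains the $\eta_k$-neighborhood of $\supp(\psi_{k,B})$.

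Put $r_{-1}=4$, $r_0=3$ and $r_1=2$. For $k\geq1$ we choose inductively a continuous function $r_{k+1}$ on $\Lambda$, with $0<r_{k+1}\leq r_k/2$, such that
\begin{itemize}
\item[$(\star)$] every trajectory that meets $\{a_s\leq r_{k+1}(s)\}$ has diameter less than $\min(r_k(s)/2,\eta_{k+2})$; in particular it is contained in $\{a_s<r_k(s)\}$.
\end{itemize}
To see that this is possible, let $s_n\to s$, and consider trajectories, for the parameters $s_n$, whose distance to $F_{s_n}^+$ tends to $0$. Their diameters tend to $0$, because every sequence $g_n\in\cT_{s_n}$ has a subsequence converging to a homeomorphism that fixes $F_s^+$. So near each $s$, every small enough constant is a suitable value for $r_{k+1}$. We glue such constants with a partition of unity on~$\Lambda$.

For $k\geq1$, let $\chi_{k,s}$ be the function on $\bbR$ that equals $1$ at $r_k(s)$, vanishes outside $(r_{k+1}(s),r_{k-1}(s))$, and is affine on the two remaining intervals. For each index $i=(k,B)$, with $B\in\cB_k$, put
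$$
\rho_{i,s}=(\chi_{k,s}\circ a_s)\,\psi_{k,B},\qquad
\omega_{i,s}=\int g_*(\rho_{i,s}\mu)\,d\kappa_s(g)-\rho_{i,s}\mu .
$$
The sum of the $\rho_{i,s}$ is the indicator function of $S\setminus F_s$. Since the elements of $\cT_s$ fix $F_s$, we get $\sum_i\omega_{i,s}=\nu_s-\mu$.

Let $C_{i,s}$ be the union of the trajectories of the points of
$$
\supp(\psi_{k,B})\cap\{r_{k+1}(s)\leq a_s\leq r_{k-1}(s)\}.
$$
This set is compact, depends upper semi-continuously on $s$, and carries $\omega_{i,s}$. By $(\star)$, used with the index $k+1$ and, when $k\geq3$, with the index $k-2$, it is contained in the open set
$$
W_{i,s}=B\cap\{r_{k+2}(s)<a_s<r_{k-2}(s)\}\subset S\setminus F_s.
$$
We sort the indices $i$ into sixteen classes, according to the residue of $k$ modulo $4$ and the color of $B$. Within one class, the sets $W_{i,s}$ are pairwise disjoint.

\medskip
\noindent\textit{Step 2: intermediate measures.}
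Let $(b_i)$ be constants that all belong to $[0,\frac12]$ or all belong to $[\frac12,1]$. Put $\rho_s=\sum_i b_i\rho_{i,s}$ and
\begin{equation}\label{e.intermediate}
m_s=\mu+\sum_i b_i\,\omega_{i,s}=(1-\rho_s)\mu+\int g_*(\rho_s\mu)\,d\kappa_s(g).
\end{equation}
We have $m_s\leq\mu+\nu_s$. Moreover $m_s\geq\mu/2$ in the first case, and $m_s\geq\nu_s/2$ in the second. So $m_s$ is admissible. For a compactly supported continuous function $\varphi$,
$$
\int\varphi\,dm_s=\int\varphi\,d\mu+\iint(\varphi\circ g-\varphi)\,\rho_s\,d\mu\,d\kappa_s(g).
$$
The function $\rho_s(x)$ is bounded, and continuous at the pairs $(s,x)$ with $x\notin F_s$, while $\varphi\circ g-\varphi$ vanishes on $F_s$. So the integrand is continuous in $(s,g,x)$ for $g\in\cT_s$. Along a convergent sequence of parameters, $g$ stays in a compact set and the integrand has its support in a fixed compact subset of $S$. Hence $m_s$ depends continuously on $s$.

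\medskip
\noindent\textit{Step 3: realizing one piece.}
Fix $i$, and suppose that both $m_s$ and $m_s+\frac12\omega_{i,s}$ are of the form~\eqref{e.intermediate}. We construct a continuous family of homeomorphisms, compactly supported in $W_{i,s}$, that send the first measure to the second.

For a compact smooth subsurface $K$, possibly empty, the conditions $C_{i,s}\subset\mathrm{Int}(K)$ and $K\subset W_{i,s}$ are open in $s$. Each $s$ satisfies them for some $K$. So there are a locally finite partition of unity $(\theta_l)_{l\geq1}$ on $\Lambda$ and subsurfaces $K_l$ such that $K_l$ satisfies these conditions on a neighborhood of $\supp(\theta_l)$. There, $\omega_{i,s}$ gives zero mass to each component of $K_l$, because trajectories are connected. Put
$$
m_s^l=m_s+\tfrac12\big(\theta_1(s)+\dots+\theta_l(s)\big)\,\omega_{i,s}.
$$
The map $h_{K_l}(m_s^{l-1},m_s^l)$ is defined and continuous for all $s$, and it is the identity where $\theta_l(s)=0$. Composing these maps in the order $l=1,2,\dots$ gives the required family. It is the identity when $\omega_{i,s}=0$.

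\medskip
\noindent\textit{Step 4: conclusion.}
Start with all the $b_i$ equal to $0$. Raise them to $\frac12$ one class at a time, and then to $1$ one class at a time. This leads from $\mu$ to $\nu_s$ in thirty-two stages. At each stage, apply Step~3 to every index of the class, with $m_s$ the measure at the beginning of the stage. The resulting homeomorphisms are supported in the pairwise disjoint sets $W_{i,s}\subset B$. For every $\varepsilon>0$, only finitely many indices $(k,B)$ satisfy $\diam(B)>\varepsilon$. So the product of these homeomorphisms and its inverse are limits of finite products, uniformly on $\Lambda\times S^+$. This product is therefore a continuous family of elements of $\homeo(S,F_s)$, and it sends $m_s$ to the measure at the end of the stage. We let $h_s$ be the composition of the thirty-two products. If $\kappa_s=\delta_{\id}$, all the $\omega_{i,s}$ vanish and $h_s=\id$.
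\end{proof}

\subsection{Proof of Theorem~\ref{t.area}}

\noindent\textit{Construction of $\Phi_\mu$.}
For $(f,F)\in\cU_\mu$, the maps $g_t=\Phi(f,F,t)$ are biregular by (P2). We apply Proposition~\ref{p.average} with $\Lambda=\cU_\mu\times[0,1]^2$. For $s=(f,F,t,u)$ we take
$$
F_s=F,\qquad \cT_s=\{g_{t'}\mid t'\in[0,1]\},\qquad \kappa_s=(1-u)\,\delta_{\id}+u\,\delta_{g_t}.
$$
Write $h_{t,u}$ for $h_s$. Then $h_{0,1}=h_{1,0}=\id$. The map $h_{t,1}$ sends $\mu$ to $(g_t)_*\mu$, and $h_{1,u}$ preserves $\mu$ because $f$ does. We define $\Phi_\mu(f,F,\cdot)$ as the concatenation of the two paths
$$
t\mapsto h_{t,1}^{-1}\,g_t \qquad\text{and}\qquad u\mapsto h_{1,1-u}^{-1}\,f .
$$
It goes from $\id$ to $f$ in $\homeo(S,F)\cap\homeo_\mu(S)$, depends continuously on $(f,F)$, and is constant if $f=\id$.

\medskip
\noindent\textit{The topological type.}
Fix a non-exceptional closed set $F\neq S$. With the notation of Section~\ref{s.hilbert}, let $G_\mu=G\cap\homeo_\mu(S)$. This group is closed in $\homeo(S)$, and the proof of Theorem~\ref{t.hilbert} shows that it is not locally compact. By Proposition~\ref{p.AR} and Theorem~\ref{t.DT}, it is enough to show that $G_\mu$ is a retract of~$G^*$.

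Fix a metric $d$ on $G^*$, and put $v(g)=d(g,G_\mu)$ and $I(g)=\{\Phi(g,F,t)\mid t\in[0,1]\}$. As in Dugundji's extension theorem~\cite{dugundji}, choose a locally finite partition of unity $(\theta_j)$ on $G^*\setminus G_\mu$ and elements $f_j\in G_\mu$ such that $d(g,f_j)\leq2v(g)$ for $g\in\supp(\theta_j)$. Let
$$
\Lambda=\{(g,\pm v(g))\mid g\in G^*\}\subset G^*\times\bbR .
$$
This space consists of two copies of $G^*$ glued along $G_\mu$. We take $F_s=F$. For $s=(g,v(g))$, we put $\cT_s=I(g)$ and $\kappa_s=\delta_g$. For $s=(g,-v(g))$ with $g\notin G_\mu$, we put
$$
\cT_s=\bigcup_{j\,:\,g\in\supp(\theta_j)}I(f_j),\qquad \kappa_s=\sum_j\theta_j(g)\,\delta_{f_j}.
$$
When $g$ tends to a point of $G_\mu$, all the $f_j$ that appear in these formulas tend to the same point. So the hypotheses of Proposition~\ref{p.average} hold. The map $h_{(g,v(g))}$ sends $\mu$ to $g_*\mu$, and $h_{(g,-v(g))}$ preserves $\mu$. Hence
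$$
g\longmapsto h_{(g,-v(g))}\;h_{(g,v(g))}^{-1}\;g
$$
is a continuous map from $G^*$ to $G_\mu$. It is the identity on $G_\mu$, where $v$ vanishes. \qed

\appendix

\section{Classical tools}

\subsection{The barycentric extension}

\begin{theo2}[Douady--Earle~{\cite[Theorem~1 and Proposition~2]{DE}}]\label{t.DE}
Every homeomorphism $\phi$ of $\bbS^1$ has an extension $\ex(\phi)$ to a homeomorphism of $\overline\bbD$, which is a real-analytic diffeomorphism of $\bbD$, with the following properties.
\begin{enumerate}
\item $\ex(A\phi B)=A\,\ex(\phi)B$ for all conformal or anticonformal automorphisms $A,B$ of $\bbD$, and $\ex(\id)=\id$.
\item $\ex(\phi)(0)=0$ if and only if $\int_{\bbS^1}\phi(\zeta)\,|d\zeta|=0$.
\item The map $\ex$ is continuous for the topologies of uniform convergence on $\bbS^1$ and $\overline\bbD$.
\end{enumerate}
\end{theo2}

\subsection{Convergence of uniformizations}

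The following is a form of Hejhal's theorem~\cite{hejhal}. We recall the short proof.

\begin{lemm}\label{l.hejhal}
Let $E_n\to E$ in $\cK$ and $z_n\to z\notin E$. Let $p_n$ be uniformizations of components of $\hC\setminus E_n$ with $p_n(0)=z_n$. Then a subsequence converges locally uniformly to a uniformization of the component $U$ of $z$ in $\hC\setminus E$.
\end{lemm}

\begin{proof}
After composing with automorphisms of $\bbD$ that tend to the identity, we may assume that $z_n=z$. By Montel's theorem, a subsequence converges to a holomorphic map $p$. Let $P$ be a uniformization of $U$ with $P(0)=z$. On each disk $\{|w|<r\}$ with $r<1$, and for large $n$, we may write $P=p_n\circ s_n$ with $s_n(0)=0$. Passing to a limit, we get $P=p\circ s$, where $s\colon\bbD\to\bbD$ is holomorphic and fixes $0$. So $p$ is not constant, and by Hurwitz's theorem it omits $E$. Thus $p=P\circ t$, where $t\colon\bbD\to\bbD$ fixes $0$. Then $t\circ s=\id$, and the Schwarz lemma shows that $t$ is a rotation.
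\end{proof}

\subsection{Absolute retracts}

All spaces here are separable and metrizable. Topological manifolds are absolute neighborhood retracts (ANRs). Absolute retracts are the contractible ANRs, and a retract of an absolute retract is an absolute retract.

\begin{theo2}[Hanner~{\cite[Theorem~7.2]{hanner}}]\label{t.hanner}
Let $H_n\colon Z\times[0,1]\to Z$ be homotopies, each between the identity of $Z$ and a map that factors through an ANR. Assume that for every $z\in Z$ and every neighborhood $V$ of $z$, there is a neighborhood $W$ of $z$ such that $H_n(W\times[0,1])\subset V$ for all large $n$. Then $Z$ is an ANR.
\end{theo2}

\begin{theo2}[Dobrowolski--Toru\'nczyk~\cite{DT}, Henderson~\cite{henderson}]\label{t.DT}
A separable, completely metrizable topological group which is an ANR and is not locally compact is an $\ell^2$-manifold. If it is also contractible, it is homeomorphic to~$\ell^2$.
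\end{theo2}

\subsection{The Oxtoby--Ulam theorem with parameters}

\begin{theo2}[Fathi~\cite{fathi}; see also~{\cite[Theorem~4.2]{yagasaki2}}]\label{t.fathi}
Let $K$ be a compact connected manifold. Let $m_0$ be a probability measure on $K$ with no atom, with full support, and with $m_0(\partial K)=0$. There is a continuous map $\sigma$ from the space of probability measures having the same null sets as $m_0$, with the weak topology, to the group of homeomorphisms of $K$ fixing $\partial K$ pointwise, such that $\sigma(m)_*m_0=m$ for every $m$.
\end{theo2}

\begin{thebibliography}{HOT18}

\bibitem[Are46]{arens} R.~Arens. Topologies for homeomorphism groups. \emph{Amer. J. Math.} 68 (1946), 593--610.

\bibitem[BCL20]{BCL} F.~B\'eguin, S.~Crovisier and F.~Le~Roux. Fixed point sets of isotopies on surfaces. \emph{J. Eur. Math. Soc.} 22 (2020), 1971--2046. Numbering refers to arXiv:1610.00686.

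\bibitem[DE86]{DE} A.~Douady and C.~J. Earle. Conformally natural extension of homeomorphisms of the circle. \emph{Acta Math.} 157 (1986), 23--48.

\bibitem[DFM26]{DFM} X.~Dong, A.~Farhath~G. and S.~Mitra. Teichm\"uller space of a closed set in the Riemann sphere. arXiv:2603.05328.

\bibitem[DT81]{DT} T.~Dobrowolski and H.~Toru\'nczyk. Separable complete ANR's admitting a group structure are Hilbert manifolds. \emph{Topology Appl.} 12 (1981), 229--235.

\bibitem[Dug51]{dugundji} J.~Dugundji. An extension of Tietze's theorem. \emph{Pacific J. Math.} 1 (1951), 353--367.

\bibitem[EM88]{EM} C.~J. Earle and C.~McMullen. Quasiconformal isotopies. In \emph{Holomorphic functions and moduli I}, MSRI Publ. 10, Springer, 1988, 143--154.

\bibitem[Fat80]{fathi} A.~Fathi. Structure of the group of homeomorphisms preserving a good measure on a compact manifold. \emph{Ann. Sci. \'Ecole Norm. Sup.} 13 (1980), 45--93.

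\bibitem[Ham66]{hamstrom} M.-E. Hamstrom. Homotopy groups of the space of homeomorphisms on a 2-manifold. \emph{Illinois J. Math.} 10 (1966), 563--573.

\bibitem[Han51]{hanner} O.~Hanner. Some theorems on absolute neighborhood retracts. \emph{Ark. Mat.} 1 (1951), 389--408.

\bibitem[Hej74]{hejhal} D.~A. Hejhal. Universal covering maps for variable regions. \emph{Math. Z.} 137 (1974), 7--20.

\bibitem[Hen70]{henderson} D.~W. Henderson. Infinite-dimensional manifolds are open subsets of Hilbert space. \emph{Topology} 9 (1970), 25--33.

\bibitem[HOT18]{HOT} L.~C. Hoehn, L.~G. Oversteegen and E.~D. Tymchatyn. Extension of isotopies in the plane. arXiv:1808.05601.

\bibitem[LC05]{lecalvez} P.~Le~Calvez. Une version feuillet\'ee \'equivariante du th\'eor\`eme de translation de Brouwer. \emph{Publ. Math. IH\'ES} 102 (2005), 1--98.

\bibitem[LM72]{lukemason} R.~Luke and W.~K. Mason. The space of homeomorphisms on a compact two-manifold is an absolute neighborhood retract. \emph{Trans. Amer. Math. Soc.} 164 (1972), 275--285.

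\bibitem[LV57]{LV} O.~Lehto and K.~I. Virtanen. Boundary behaviour and normal meromorphic functions. \emph{Acta Math.} 97 (1957), 47--65.

\bibitem[OT10]{OT} L.~G. Oversteegen and E.~D. Tymchatyn. Extending isotopies of planar continua. \emph{Ann. of Math.} 172 (2010), 2105--2133.

\bibitem[Yag00]{yagasaki} T.~Yagasaki. Homotopy types of homeomorphism groups of noncompact 2-manifolds. \emph{Topology Appl.} 108 (2000), 123--136. arXiv:math/0010223.

\bibitem[Yag07]{yagasaki2} T.~Yagasaki. Groups of measure-preserving homeomorphisms of noncompact 2-manifolds. \emph{Topology Appl.} 154 (2007), 1521--1531. arXiv:math/0507328.

\end{thebibliography}

\end{document}
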